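\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, natbib}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\SaS}{S$\alpha$S}
\newcommand{\BX}{{\bf X}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cU}{{\mathcal U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Isomorphism of stable and Gaussian processes]{Null flows,
singular spectra and the isomorphism of stationary stable and Gaussian
processes}
\author{Claude}
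\date{Autonomous unpublished manuscript}

\thanks{\textup{2020} {\it Mathematics Subject Classification},
Primary 60G10, 60G52, 37A35; Secondary 37A40, 60G15.}

\begin{abstract}
\noindent
We prove an isomorphism theorem for stationary processes of zero
entropy. Under a quasi-invariance condition on its singular spectral
measure, an ergodic Gaussian process is isomorphic to a Poisson
suspension and, for every $0<\alpha<2$, to symmetric $\alpha$-stable
processes generated by conservative null flows of the types
${\rm II}_\infty$ and ${\rm III}_\lambda$, $0<\lambda\leq 1$. In
particular, Poisson suspensions and Gaussian systems of zero entropy
need not be disjoint, and neither the spectral measure class nor the
flow is an isomorphism invariant in zero entropy.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $\BX=(X(t),\, t\in T)$, with $T=\Z$ or $T=\R$, be a real-valued
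measurable stationary symmetric $\alpha$-stable (\SaS) process. If
$\alpha=2$ the process is Gaussian, and one studies it through its
spectral measure. If $0<\alpha<2$ one studies it through a flow. By
\cite{rosinski:1995}, in law,
\begin{equation} \label{e:process}
X(t)=\int_E f_t(x)\, M(dx), \qquad
f_t=a_t\left(\frac{dm\circ\phi_t}{dm}\right)^{1/\alpha} f\circ\phi_t,
\end{equation}
where $M$ is a \SaS\ random measure with control measure $m$,
$(\phi_t)$ is a measurable nonsingular flow on $(E,m)$, $(a_t)$ is a
$\pm1$-valued cocycle and $f\in L^\alpha(m)$. When the supports of the
$f_t$ cover $E$, the flow is said to generate the process.
\cite{samorodnitsky:2005} split $\BX$ into independent parts generated
by a dissipative, a conservative null and a positive flow, and proved
that $\BX$ is ergodic exactly when the last part is absent. This is the
stable version of the criterion that a Gaussian process is ergodic
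exactly when its spectral measure has no atoms.

It is then natural to ask how much of the flow can be seen in the
dynamics of an ergodic stable process, and whether the dynamics can
tell a stable process from a Gaussian one at all. Call two stationary
families of random variables {\it isomorphic} if they can be defined on
one probability space so that they are stationary under the same group
of shifts $(\theta_t)$ and generate the same $\sigma$-field modulo null
sets. This is the usual isomorphism of the corresponding measure
preserving systems. For dissipative flows little can be seen. The
sequences they generate are Bernoulli \citep{roy:2007}, and by
\cite{ornstein:1970} all Bernoulli shifts of infinite entropy, Gaussian
white noise among them, are isomorphic. The question is therefore about
conservative null flows, and above all about processes of zero entropy,
to which Ornstein's theory does not apply. A Gaussian process has zero
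entropy if and only if its spectral measure is singular; see
\cite{delarue:1993}.

Stable processes are tied to Poisson processes by the {\it Maharam
extension}
\begin{equation} \label{e:maharam}
\tilde\phi_t(x,z)=\Bigl(\phi_t(x),\, z\,\frac{dm\circ\phi_t}{dm}(x)\Bigr),
\qquad (x,z)\in \tilde E=E\times(0,\infty),
\end{equation}
which preserves the measure $\mu=m(dx)\,z^{-2}dz$. A Poisson random
measure with mean measure $\mu$ whose points move under
$(\tilde\phi_t)$ is a stationary system, the {\it Poisson suspension}
of $(\tilde\phi_t)$. Once the points are given random signs, $\BX$ is a
factor of it; see \cite{roy:2012}.

The results available in zero entropy all separate the systems from one
another. A Gaussian system with simple spectrum determines the class of
its spectral measure \citep{lemanczyk:parreau:thouvenot:2000}. Under a
spectral assumption a Poisson suspension is not isomorphic to any
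Gaussian system \citep{roy:2009}, and it can be prime
\citep{parreau:roy:2015}. \cite{janvresse:roy:delarue:2017} found
suspensions that are disjoint from every standard Gaussian system,
meaning that the only stationary coupling is the independent one.
Whether Poisson suspensions and Gaussian systems of zero entropy are
always disjoint is listed as an open problem by
\cite{kanigowski:lemanczyk:2020}.

We show that they can even be isomorphic. We introduce a class of
continuous singular measures, called {\it cascades}, and prove that the
Gaussian process whose spectral measure is a cascade is isomorphic to a
Poisson suspension and, for every $0<\alpha<2$, to a \SaS\ process. The
flow generating that process is ergodic, conservative and null, and its
type can be prescribed to be ${\rm II}_\infty$ or any
${\rm III}_\lambda$ with $0<\lambda\leq1$. The Gaussian process is also
isomorphic to its own part in any band of frequencies, however narrow.
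Thus a single system of zero entropy can have many Gaussian, Poisson
and stable descriptions, as a Bernoulli shift does.

The isomorphism is built by giving each Poisson point a sequence of
Gaussian noises, and cutting and reassembling these noises according to
the ranks of the points. Several ingredients come from earlier work.
The cutting uses a system of imprimitivity in the sense of
\cite{mackey:1949}; groups of quasi-invariance of singular measures
were studied from a related point of view by
\cite{aaronson:nadkarni:1987} and \cite{host:mela:parreau:1991}. Our
flows are infinite products of the kind studied by
\cite{danilenko:lemanczyk:2022}, and we find their types along the
lines of that paper and of \cite{arano:isono:marrakchi:2021}. The idea
of generating a decreasing sequence of $\sigma$-fields by independent
innovations, by making its steps very large, goes back to the lacunary
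isomorphism theorem of \cite{vershik:1968}. Here the innovations must,
in addition, be stationary in time.

Cascades and the Gaussian processes they define are the subject of
Section \ref{s:gauss}. Section \ref{s:stable} contains the main result,
Theorem \ref{t:main}. An explicit cascade is given in Section
\ref{s:examples}.

\section{Stationary Gaussian processes: cascades and frequency bands}
\label{s:gauss}

Let $\hat T=\R/2\pi\Z$ if $T=\Z$ and $\hat T=\R$ if $T=\R$, and let
$\hat T_+$ be $(0,\pi)$ or $(0,\infty)$, respectively. Write
$e_t(v)=e^{itv}$, and let $U_t$ be multiplication by $e_t$. For a finite
measure $\tau$ on $\hat T$ let
$$
Q(\tau)=\{s\in\hat T:\ \tau(\cdot+s)\sim\tau\},
$$
a Borel subgroup of $\hat T$. A finite measure $\sigma$, singular with
respect to the Lebesgue measure, is a {\it cascade} if
$\sigma=\sum_{i=1}^\infty\sigma_i$, where the $\sigma_i$ are nonzero,
symmetric, atomless and mutually singular, and
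\begin{equation} \label{e:cascade}
\sigma_{i+1} \ \text{ is concentrated on } \ Q(\sigma_i), \qquad i\geq1.
\end{equation}
If $s\in Q(\sigma_{i+1})$, then both $v$ and $v+s$ belong to
$Q(\sigma_i)$ for $\sigma_{i+1}$-a.e.\ $v$. Hence
$Q(\sigma_{i+1})\subset Q(\sigma_i)$, and all $\sigma_j$ with $j>i$ are
concentrated on $Q(\sigma_i)$. Being uncountable, the group
$Q(\sigma_i)$ is dense, so every $\sigma_i$ has full support.

A {\it noise} over a separable complex Hilbert space $H$ is a linear
family $(W(h),\,h\in H)$ of circularly symmetric complex Gaussian
variables with $\E|W(h)|^2=\|h\|^2$. We always use versions that are
jointly measurable in $h$ and the sample point. Conditioning shows the
following. If $W$ is independent of a $\sigma$-field $\cB$, and $A$ is a
$\cB$-measurable unitary operator from $H'$ onto $H$, then
$W'(h)=W(Ah)$ is a noise over $H'$, and
\begin{equation} \label{e:gauge}
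W' \text{ is independent of } \cB, \qquad
\cB\vee\sigma(W')=\cB\vee\sigma(W).
\end{equation}

We denote by $\cG(\tau)$ the system consisting of a noise over
$L^2(\tau)$ and the shifts $W(h)\circ\theta_t=W(U_th)$. It is weakly
mixing if $\tau$ is atomless. By the spectral representation, the real
Gaussian process with a symmetric atomless spectral measure $\tau$ is
isomorphic to $\cG(\tau|_{\hat T_+})$; see
\cite{cornfeld:fomin:sinai:1982} for both facts. Products of systems
are independent products. Given a cascade, let
$$
\cG_\infty=\prod_{i=1}^\infty\cG(\sigma_i)^{\N}.
$$

\begin{theorem} \label{t:bands}
Let $\sigma$ be a cascade and $O$ a nonempty symmetric open subset of
$\hat T$. Then the stationary Gaussian process with spectral measure
$\sigma|_O$ is isomorphic to $\cG_\infty$.
\end{theorem}

We need two lemmas. The first one is used again in Section
\ref{s:stable}.

\begin{lemma} \label{l:calculus}
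Let $\tau$ and $\rho$ be nonzero finite measures, with $\rho$
concentrated on $Q(\tau)$. Let $\cU\subset L^2(\rho)$ be the set of
functions of modulus one. One can identify $L^2(\tau)$ with
$L^2(Y,\nu)$ for a standard probability space $(Y,\nu)$, and find
$u_y\in\cU$ with $u_y(s)$ jointly measurable in $(y,s)$, so that the
following holds. For a bounded Borel function $F$ on $\cU$, the
operator $\Pi(F)$ of multiplication by $y\mapsto F(u_y)$ satisfies
\begin{equation} \label{e:covariance}
U_{-t}\,\Pi(F)\,U_t=\Pi\bigl(F(e_t\,\cdot)\bigr),\qquad t\in T.
\end{equation}
\end{lemma}
\begin{proof}
The operators
$$
V_sh(v)=h(v+s)\Bigl(\frac{d\tau(\cdot+s)}{d\tau}(v)\Bigr)^{1/2},
\qquad s\in Q(\tau),
$$
are unitary on $L^2(\tau)$. They commute, depend measurably on $s$, and
satisfy $U_{-t}V_sU_t=e_t(s)V_s$. By the spectral theorem we may
identify $L^2(\tau)$ with some $L^2(Y,\nu)$ so that, for $\rho$-a.e.\
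$s$, $V_s$ is multiplication by $u_y(s)$, a jointly measurable function
of modulus one. If $F(u)=\int ku\,d\rho$ with $k\in L^2(\rho)$, then
$\Pi(F)=\int k(s)V_s\,\rho(ds)$, and (\ref{e:covariance}) holds. These
functions generate the Borel $\sigma$-field of $\cU$. The class of $F$
satisfying (\ref{e:covariance}) is an algebra that contains the
constants and is closed under conjugation and bounded pointwise limits,
so it contains all bounded Borel functions.
\end{proof}

\begin{lemma} \label{l:absorb}
In the setting of Lemma \ref{l:calculus}, suppose that $\tau$ is
singular and $\rho$ is atomless. Then for every nonempty open set $O$
the systems $\cG(\tau|_O)\times\cG(\rho)$ and
$\cG(\tau)^\N\times\cG(\rho)$ are isomorphic.
\end{lemma}
\begin{proof}
Let $\omega$ be the noise of $\cG(\rho)$. Let $\cM$ be the von Neumann
algebra of essentially bounded $\sigma(\omega)$-measurable random
operators $A$ on $L^2(\tau)$ such that $A\circ\theta_t=U_{-t}AU_t$
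a.s.\ for each $t$. It contains $L^\infty(\tau)$, acting by
multiplication. It suffices to find isometries $A_1,A_2,\ldots$ in
$\cM$ with
\begin{equation} \label{e:isometries}
\sum_{r=1}^\infty A_rA_r^*=\one_O.
\end{equation}
Indeed, let $W$ be the noise of $\cG(\tau|_O)$ and put
$W^r(h)=W(A_rh)$. By (\ref{e:gauge}) the $W^r$ are independent noises
over $L^2(\tau)$, independent of $\omega$, which together with $\omega$
determine $W$. Moreover, $W^r(h)\circ\theta_t=W^r(U_th)$.

We use the following facts about von Neumann algebras on separable
spaces \citep[Chapters 6 and 8]{kadison:ringrose:1986}. A nonzero
projection $p$ such that $p\cM p$ has no nonzero finite normal trace is
properly infinite. A properly infinite projection is equivalent to its
central support, and it is the sum of an infinite sequence of
orthogonal projections equivalent to it. A projection dominating one
that is equivalent to the identity is itself equivalent to the
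identity. Let $p=\one_I$ for an open interval $I\subset O$. By these
facts, (\ref{e:isometries}) follows if $p$ has central support $1$ and
$p\cM p$ has no nonzero finite normal trace.

If $A\in\cM$, then $\E A$ commutes with all $U_t$, so that
$\E A\in L^\infty(\tau)$. Since $\cG(\rho)$ is ergodic,
\begin{equation} \label{e:mean.erg}
\text{the averages of } U_{-t}AU_t \text{ over } 0\leq t\leq L
\text{ converge weak$^*$ to } \E A \text{ as } L\to\infty.
\end{equation}
By (\ref{e:covariance}) the unitary operator
$J=\Pi\bigl(u\mapsto\exp\{i\sqrt2\re\omega(u)\}\bigr)$ belongs to
$\cM$. Since $JU_tJ^*=U_t(J\circ\theta_t)J^*$, and the law of
$\omega((e_t-1)u)$ does not depend on $u\in\cU$, we have
$$
\E[JU_tJ^*]=\exp\Bigl\{-\int(1-\cos ts)\,\rho(ds)\Bigr\}U_t
=\hat\eta(t)U_t.
$$
Here $\eta$ is a symmetric compound Poisson law concentrated on
$Q(\tau)$. Its support is an uncountable closed subgroup, hence all of
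$\hat T$. The same formula holds with $J$ and $J^*$ interchanged. As
$\tau*\eta\ll\tau$, convolution with $\eta$ is weak$^*$ continuous on
$L^\infty(\tau)$, and the $e_t$ span a weak$^*$ dense subspace.
Therefore
\begin{equation} \label{e:convolution}
\E[JgJ^*]=\E[J^*gJ]=\eta*g,\qquad g\in L^\infty(\tau).
\end{equation}

Let $c$ be a central projection with $cp=0$. By (\ref{e:mean.erg}),
$c\in L^\infty(\tau)$. Taking expectations in $cJpJ^*=0$ gives
$c\,(\eta*\one_I)=0$, and $\eta*\one_I>0$ everywhere. So $c=0$, and $p$
has central support $1$.

Let $\tr$ be a finite normal trace on $p\cM p$. On $pL^\infty(\tau)$ it
is given by a finite measure $\kappa\ll\tau$ on $I$. It is invariant
under conjugation by $pU_t$, so $\tr A=\tr\E A$ by (\ref{e:mean.erg}).
For $g,h\in pL^\infty(\tau)$ and $b=pJp$, the identity
$\tr(hbgb^*)=\tr(gb^*hb)$ and (\ref{e:convolution}) give
$$
\int h\,(\eta*g)\,d\kappa=\int g\,(\eta*h)\,d\kappa.
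$$
Thus $\kappa(dv)\eta(ds)$, restricted to $\{v\in I,\,v+s\in I\}$, is
invariant under $(v,s)\mapsto(v+s,-s)$. Since $\eta$ is symmetric, for
$\eta$-a.e.\ $s$ we have $\kappa(B+s)=\kappa(B)$ whenever $B$ and $B+s$
lie in $I$. Such $s$ are dense, so $\kappa$ is a multiple of the
Lebesgue measure on $I$. But $\kappa$ is singular. Hence $\kappa=0$ and
$\tr p=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bands}]
With $O_+=O\cap\hat T_+$, the process is isomorphic to
$\prod_i\cG(\sigma_i|_{O_+})$. For every odd $i$, apply Lemma
\ref{l:absorb} to the factors with indices $i$ and $i+1$. This replaces
the $i$th factor by $\cG(\sigma_i)^\N$. Then, for every even $i$, apply
the lemma to the $i$th factor and one of the copies of
$\cG(\sigma_{i+1})$.
\end{proof}

\begin{remark} \label{rk:bands}
{\rm
Taking disjoint sets $O$, we obtain infinitely many isomorphic ergodic
Gaussian processes of zero entropy whose spectral measures are mutually
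singular.
}
\end{remark}

\section{Stable processes} \label{s:stable}

The dilations $z\mapsto e^wz$, $w\in\R$, commute with the Maharam
extension (\ref{e:maharam}) of a flow, and so they act on its ergodic
components. Suppose that this action is the translation on $\R/\LL$ for
a closed subgroup $\LL$. Then the flow is ergodic. It has {\it type}
${\rm III}_1$ if $\LL=\R$, and type ${\rm III}_\lambda$ if
$\LL=\Z\log\lambda$ with $0<\lambda<1$. If $\LL=\{0\}$, it has an
equivalent $\sigma$-finite invariant measure, and it has type
${\rm II}_\infty$ if it is also null. See \cite{danilenko:silva:2008}.

\begin{theorem} \label{t:main}
Let $\sigma$ be a cascade and $0<\alpha<2$. Choose one of the types
${\rm II}_\infty$ and ${\rm III}_\lambda$, $0<\lambda\leq1$. There are
an ergodic conservative null flow $(\phi_t)$ of that type on a standard
probability space $(E,m)$, and a function $f\in L^\alpha(m)$, such that
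the following are isomorphic:

(i) the stationary Gaussian process with spectral measure $\sigma$;

(ii) the \SaS\ process (\ref{e:process}), with $a_t\equiv1$;

(iii) the Poisson suspension of the Maharam extension of $(\phi_t)$.

\noindent All three are weakly mixing and have zero entropy.
\end{theorem}

We first construct a family of flows and kernels depending on
parameters, and prove three lemmas about it. The parameters are chosen
afterwards.

\medskip
{\it The flow.} Let $K$ be $\{0\}$, $\{0,-\log\lambda\}$ or
$\{0,1,\sqrt2\}$, according as the type is ${\rm II}_\infty$,
${\rm III}_\lambda$ with $\lambda<1$, or ${\rm III}_1$. Let $\LL$ be the
closed group generated by $K$. The parameters of {\it level} $j\geq1$
are a number $\beta_j\geq2^j$, a frequency $s_j\in\hat T$, a positive
integer $L_j$, a number $\delta_j>0$ and a Borel set $C_j$ with
$\sigma_j(C_j)>0$. We always require $L_{j+1}>L_j$ and
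$\delta_{j+1}\leq\delta_j/2$.

The number $\beta_j$ determines a positive step function $g_j$ on
$(0,1)$ with integral $1$. For each $w\in K$ it equals $\beta_je^w$ on
an interval of length $(1-1/\beta_j)/(|K|\beta_je^w)$, and it is
constant on the remaining interval. That constant is at most
$2/\beta_j$, so $g_j\to0$ in measure as $\beta_j\to\infty$.

Realize $\cG(\sigma_j)$ as a measurable measure preserving flow $(R_t)$
on a standard probability space $(E_j,P_j)$, and write $x_j(h)$ for the
noise at the point $x_j\in E_j$. Let
$k_j=\sigma_j(C_j)^{-1/2}\one_{C_j}$. For a function $u$ of modulus
one, $x_j(uk_j)$ is a standard complex Gaussian variable, so
$\exp\{-|x_j(uk_j)|^2\}$ is uniform on $(0,1)$. Put
$$
G_j(u)=g_j\bigl(e^{-|x_j(uk_j)|^2}\bigr),\qquad
\zeta_j=\frac{x_j(k_j)}{|x_j(k_j)|},\qquad
d_j(u)=\|g_j\|_\infty\,P_j\bigl(G_j(u)\neq G_j(1)\bigr).
$$
Each $G_j(u)$ is a probability density, and
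$G_j(u)\circ R_t=G_j(e_tu)$. Also, $d_j(uu')\leq d_j(u)+d_j(u')$,
because multiplication by $u'$ preserves the law of the noise.

For $i\geq1$ apply Lemma \ref{l:calculus} to $\tau=\sigma_i$ and
$\rho=\sum_{j>i}\sigma_j$, and denote the resulting objects by $Y_i$,
$\nu_i$, $u_y$ and $\Pi_i$. They do not depend on the parameters. We
write $\nu_i$ also for the law of $u_y$. We require that, for
$1\leq i<j$ and $|t|\leq L_j$,
\begin{equation} \label{e:slow}
\int d_j\,d\nu_i\leq\delta_j,\qquad d_j(e_t)\leq\delta_j,\qquad
\int\bigl|\zeta_j\circ R_t-e^{its_j}\zeta_j\bigr|^\alpha G_j(1)\,dP_j
\leq\delta_j.
\end{equation}

\begin{lemma} \label{l:slow}
For any $\beta_j$, $s_j$, $L_j$ and $\delta_j$ there is a set $C_j$ for
which (\ref{e:slow}) holds.
\end{lemma}
\begin{proof}
Let $\epsilon>0$. For each $i<j$, the map taking $v$ to the function
$y\mapsto u_y(v)$ is measurable with values in the separable space
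$L^1(\nu_i)$. Since $\sigma_j$ has full support, the
$\epsilon$-neighborhood of $s_j$ contains a set $C_j$ of positive
$\sigma_j$-measure on which each of these maps oscillates by at most
$\epsilon$. Let $c(u)=|\langle uk_j,k_j\rangle|$, the modulus of the
average of $u$ over $C_j$. Comparing this average with the value at one
point of $C_j$, we get $\int(1-c)\,d\nu_i\leq\epsilon$. Furthermore,
for $|t|\leq L_j$,
$$
1-c(e_t)\leq\|e_tk_j-e^{its_j}k_j\|\leq L_j\epsilon.
$$
The joint law of $|x_j(uk_j)|$ and $|x_j(k_j)|$ depends only on $c(u)$.
Since $g_j$ is a step function, $d_j(u)$ is a bounded function of
$c(u)$ that tends to $0$ as $c(u)\to1$. This gives the first two
inequalities for small $\epsilon$. The third one follows from the bound
on $\|e_tk_j-e^{its_j}k_j\|$ and the boundedness of $g_j$.
\end{proof}

Let $E=\prod_jE_j$ and $m=\bigotimes_jG_j(1)P_j$, and let $\phi_t$ act
as $R_t$ in each coordinate. For $n\geq0$ put
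$$
\Lambda_n=\prod_{j\leq n}G_j(1),\qquad
\Delta_n(u)=\sum_{j>n}d_j(u),\qquad
D_n(u)=\prod_{j>n}\frac{G_j(u)}{G_j(1)}.
$$
By (\ref{e:slow}),
\begin{equation} \label{e:Delta}
\int\Delta_n\,d\nu_i\leq2\delta_{n+1}\ \ (1\leq i\leq n),\qquad
\Delta_n(e_t)\leq2\delta_{n+1}\ \ (|t|\leq L_{n+1}).
\end{equation}
The event $\{G_j(u)\neq G_j(1)\}$ has probability at most $d_j(u)$ under
both $G_j(1)P_j$ and $G_j(u)P_j$. Hence, if $\Delta_n(u)<\infty$, then
$m$-a.e.\ only finitely many factors of $D_n(u)$ differ from $1$. By
Kakutani's theorem $D_n(u)$ is then the density of
$\bigotimes_{j>n}G_j(u)P_j$ with respect to
$\bigotimes_{j>n}G_j(1)P_j$, and
\begin{equation} \label{e:D}
\int_{\{D_n(u)\neq1\}}\bigl(1+D_n(u)\bigr)\,dm\leq2\Delta_n(u).
\end{equation}
In particular, $(\phi_t)$ is nonsingular, with
$dm\circ\phi_t/dm=D_0(e_t)$.

On $\tilde E$ we use the {\it heights} $z_n=z/\Lambda_n$. In the
coordinates $(x,z_n)$,
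\begin{equation} \label{e:mu}
\mu=m_n(dx)\,z_n^{-2}dz_n,\qquad
m_n=\Lambda_n^{-1}m=P_{\leq n}\otimes\bigotimes_{j>n}G_j(1)P_j,
\end{equation}
where $P_{\leq n}=P_1\otimes\cdots\otimes P_n$. The notation
$x_{\leq n}$ and $x_{>n}$ is used similarly. For $i\leq n$ and
$\Delta_i(u)<\infty$ define
\begin{equation} \label{e:Z}
Z_{i,n}(u)=z_n\prod_{i<j\leq n}G_j(u),\qquad
Z_i(u)=z_iD_i(u)=Z_{i,n}(u)D_n(u).
\end{equation}
Each of these is $z_n$ times a function of $x$ with $m_n$-mean $1$, so
it maps $\mu$ to the measure $z^{-2}dz$. Since
$z_i\circ\tilde\phi_t=z_iD_i(e_t)$ and
$D_i(u)\circ\phi_t=D_i(e_tu)/D_i(e_t)$, we have
\begin{equation} \label{e:Z.shift}
Z_i(u)\circ\tilde\phi_t=Z_i(e_tu)\qquad\mu\text{-a.e.}
\end{equation}

\medskip
{\it The Gaussian noises.} Let $N$ be a Poisson random measure on
$\tilde E$ with mean measure $\mu$, and let $\theta_t$ move its points by
$\tilde\phi_t$. The coordinates of a point $p$ are written $x_j^p$ and
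$z_n^p$. Let $\cB_i$ and $\cA_n$ be the $\sigma$-fields generated by the
images of $N$ under $(z_i,x_{>i})$ and under $(z_n,x_{\leq n})$,
respectively. The $\cB_i$ decrease, and the $\cA_n$ increase to
$\sigma(N)$.

Let $\one_i^{r,p}(u)$ be the indicator that $p$ has the $r$th largest
value of $Z_i(u)$ among the points of $N$. By Fubini's theorem, almost
surely this ranking is a bijection between the points and $\N$ for
$\nu_i$-a.e.\ $u$. For $i,r\geq1$ and $h\in L^2(\sigma_i)$ define
\begin{equation} \label{e:W}
W_i^r(h)=\sum_p x_i^p\bigl(\Pi_i(\one_i^{r,p})h\bigr).
\end{equation}
Number the points in the order of decreasing $z_i$. By (\ref{e:mu}),
the $x_i^p$ are then independent noises, independent of $\cB_i$. The
matrix of projections $\Pi_i(\one_i^{r,p})$ is $\cB_i$-measurable. It
defines a unitary operator on $L^2(Y_i,\nu_i;\ell^2)$, because for
a.e.\ $y$ it permutes the coordinates of $\ell^2$. Hence the series
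(\ref{e:W}) converges in $L^2$ and, by (\ref{e:gauge}), the $W_i^r$,
$r\geq1$, are independent noises, independent of $\cB_i$. As they are
$\cB_{i-1}$-measurable, all the noises $W_i^r$, $i,r\geq1$, are
independent.

The sum (\ref{e:W}) is the same for every $\cB_i$-measurable numbering
of the points. The shift $\theta_t$ turns $x_i^p(\cdot)$ into
$x_i^p(U_t\,\cdot)$ and, by (\ref{e:Z.shift}), $\one_i^{r,p}$ into
$\one_i^{r,p}(e_t\,\cdot)$. So (\ref{e:covariance}) gives
$W_i^r(h)\circ\theta_t=W_i^r(U_th)$. We conclude that $W=(W_i^r)$ is a
copy of $\cG_\infty$ inside the Poisson suspension. We will choose the
parameters so that it generates $\sigma(N)$.

For $i\leq n$ define $W_{i,n}^r$ by (\ref{e:W}), but with the points
ranked by $Z_{i,n}(u)$. Let $\Gamma_1<\Gamma_2<\ldots$ be the values of
$1/z_n$; they form a unit rate Poisson process. The ranking by
$Z_{i,n}$ uses only $(z_n,x_{i+1},\ldots,x_n)$. Applying
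(\ref{e:gauge}) successively for $i=n,n-1,\ldots,1$, we obtain
\begin{equation} \label{e:An}
\cA_n=\sigma\bigl(\Gamma_q,\ W_{i,n}^r:\ q,r\geq1,\ i\leq n\bigr).
\end{equation}

To compare the two rankings, fix $u$ and $a>0$. The probability that
fewer than $r$ points have $Z_{i,n}(u)>a$ is at most $ra$, by Markov's
inequality. By (\ref{e:D}) and (\ref{e:mu}), the mean number of points
with $D_n(u)\neq1$ and $\max(Z_{i,n}(u),Z_i(u))>a$ is at most
$2\Delta_n(u)/a$. So the two points of rank $r$ differ with probability
at most $ra+2\Delta_n(u)/a$. Optimizing in $a$ and conditioning on
$\cB_i$ in (\ref{e:W}), we get
\begin{equation} \label{e:W.close}
\E\bigl|W_i^r(h)-W_{i,n}^r(h)\bigr|^2\leq
2\int_{Y_i}|h(y)|^2\min\Bigl(1,3\sqrt{r\Delta_n(u_y)}\Bigr)\nu_i(dy).
\end{equation}
By (\ref{e:Delta}), for fixed $i$, $r$ and $h$ the right hand side
tends to $0$ as $\delta_{n+1}\to0$, uniformly in all other parameters.

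The next lemma removes the variables $\Gamma_q$ from (\ref{e:An}).

\begin{lemma} \label{l:forget}
Fix the parameters of the levels $1,\ldots,n$, a variable
$\Phi\in L^2(\cA_n)$ and $\epsilon>0$. For every large enough
$\beta_{n+1}$, $\Phi$ is within $\epsilon$ in $L^2$ of a bounded
Lipschitz function of finitely many of the variables
$$
W_{i,n}^r(h)\ \ \bigl(i\leq n,\ h\in L^2(\sigma_i)\bigr),\qquad
W_{n+1,n+1}^r(k_{n+1}),\qquad r\geq1.
$$
The function does not depend on the remaining parameters.
\end{lemma}
\begin{proof}
Let $\Gamma_1'<\Gamma_2'<\ldots$ be the values of $1/z_{n+1}$. The
variable $\xi_r=W_{n+1,n+1}^r(k_{n+1})$ is the value of
$x_{n+1}(k_{n+1})$ at the point corresponding to $\Gamma_r'$. With
$\gamma_r=g_{n+1}(e^{-|\xi_r|^2})$, this point has
$1/z_n=\Gamma_r'/\gamma_r$. By (\ref{e:mu}), the joint law of $\Phi$
and the variables in the statement does not depend on the remaining
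parameters.

The sequence $(\Gamma_q)$ is the increasing rearrangement of
$(\Gamma_r'/\gamma_r)$. Let $(\Gamma_q^*)$ be that of $(r/\gamma_r)$; it
is a function of the $\xi_r$. We claim that $\Gamma_q^*-\Gamma_q\to0$
in probability as $\beta_{n+1}\to\infty$. Given $\epsilon'>0$, choose
$b$ and $r_0$, not depending on $\beta_{n+1}$, so that with probability
at least $1-\epsilon'$
$$
\Gamma_q<b\quad\text{and}\quad
|\log(\Gamma_r'/r)|\leq\epsilon'\ \text{ for all } r>r_0.
$$
Each $\gamma_r$ tends to $0$ in probability. Hence, with probability
tending to $1$, all the numbers $\Gamma_r'/\gamma_r$ and $r/\gamma_r$
with $r\leq r_0$ exceed $e^{\epsilon'}b$. When both events occur, the
indices $r\leq r_0$ contribute to the first $q$ terms of neither
rearrangement, and so $|\log(\Gamma_q^*/\Gamma_q)|\leq\epsilon'$. This
proves the claim.

By (\ref{e:An}), $\Phi$ is within $\epsilon/3$ of a bounded Lipschitz
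function of finitely many $\Gamma_q$ and $W_{i,n}^r(h)$. For large
$\beta_{n+1}$, replacing $\Gamma_q$ by $\Gamma_q^*$ changes it by less
than $\epsilon/3$. The result is measurable with respect to the
variables in the statement, and one more approximation finishes the
proof.
\end{proof}

\medskip
{\it The kernel.} Let $N^\pm$ be the union of two independent copies of
$N$, whose points carry the signs $\varepsilon_p=1$ and
$\varepsilon_p=-1$, respectively. Let $\cA_n^\pm$ be generated by its
image under $(\varepsilon,z_n,x_{\leq n})$. The series
$$
M(h)=\sum_p\varepsilon_p\,(z^p)^{1/\alpha}h(x^p),\qquad h\in L^\alpha(m),
$$
summed in the order of decreasing $z$, is, up to a constant factor, the
integral of $h$ with respect to a \SaS\ random measure with control
measure $m$ \citep[Section 3.10]{samorodnitsky:taqqu:1994}. We extend it
to complex $h$ by linearity. Convergence in $L^\alpha(m)$ implies
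convergence of the integrals in probability. Given the unsigned points,
the series has independent symmetric signs and square summable
coefficients, so the order of summation is immaterial. In particular,
$X(t)=M(f_t)$ satisfies $X(t)=X(0)\circ\theta_t$.

Fix an orthonormal basis in each $L^2(\sigma_i)$. Consider the constant
$1$ and the functions $x_i(h)$, with $i\leq n$ and $h$ in the basis. Fix
a sequence $(\psi_{n,l},\,l\geq1)$ of these functions in which each one
is repeated on arbitrarily long intervals of $l$. Define
\begin{equation} \label{e:f}
b_n=\sum_{l=1}^\infty2^{-l}\re\bigl(\psi_{n,l}\,\zeta_{n+1}^{\,l}\bigr),
\qquad
f=\sum_{n=1}^\infty\delta_n\Lambda_n^{-1/\alpha}b_n.
\end{equation}
Since $\|b_n\|_{L^2(m_n)}\leq1$, we have
$\int|\Lambda_n^{-1/\alpha}b_n|^\alpha dm\leq1$, and so
$f\in L^\alpha(m)$. Write the $n$th partial sum of the series for $f$ as
$\Lambda_n^{-1/\alpha}F_n(x_{\leq n},\zeta_{n+1})$. The function $F_n$
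depends only on the levels $1,\ldots,n$. Under $m_n$, the variable
$\zeta_{n+1}$ is uniform on the circle and independent of $x_{\leq n}$.
Let
$$
f_{t,n}=\Lambda_n^{-1/\alpha}
F_n\bigl(R_tx_{\leq n},\,e^{its_{n+1}}\zeta_{n+1}\bigr),
\qquad X_n(t)=M(f_{t,n}).
$$
There is a constant $c_n$, depending only on $\alpha$ and the levels
$1,\ldots,n$, such that
\begin{equation} \label{e:X.close}
\int|f_t-f_{t,n}|^\alpha dm\leq c_n(\delta_{n+1}+\delta_{n+1}^\alpha),
\qquad|t|\leq L_{n+1}.
\end{equation}
Indeed, the map $f\mapsto f_t$ is an isometry, so the tail of the series
for $f$ contributes at most a multiple of $\delta_{n+1}^\alpha$. The
partial sum is mapped to
$$
\Lambda_n^{-1/\alpha}D_n(e_t)^{1/\alpha}
F_n(R_tx_{\leq n},\,\zeta_{n+1}\circ R_t).
$$
The function $\zeta\mapsto F_n(\cdot,\zeta)\in L^2(P_{\leq n})$ is
bounded and Lipschitz. Integrate first over $x_{\leq n}$. Then use the
last inequality in (\ref{e:slow}) on $\{D_n(e_t)=1\}$, and
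(\ref{e:Delta}) and (\ref{e:D}) on its complement.

\begin{lemma} \label{l:decode}
Fix the parameters of the levels $1,\ldots,n$. For Lebesgue almost every
$s_{n+1}$ we have $\cA_n^\pm\subset\sigma(X_n(t),\,t\in T)$.
\end{lemma}
\begin{proof}
Expand $F_n=\sum_{l\in\Z}F_{n,l}(x_{\leq n})\zeta^l$. For $l\geq1$ we
have $F_{n,l}=\delta_n2^{-l-1}\psi_{n,l}$. Let $\rho_l$ be the spectral
measure of $F_{n,l}\in L^2(P_{\leq n})$ under $(R_t)$. Let $\Sigma$ be a
Lebesgue null Borel set that contains $0$ and carries $\sigma$. It
carries $\rho_l$ for all $l\geq1$. By Fubini's theorem, almost every $s$
satisfies $\rho_l(\Sigma+ks)=0$ for all $l\in\Z$ and all integers
$k\neq0$. Let $s_{n+1}=s$ be such a point.

Under the measure preserving flow
$(x_{\leq n},\zeta)\mapsto(R_tx_{\leq n},e^{its}\zeta)$, the spectral
measure of $F_{n,l}\zeta^l$ is $\rho_l$ translated by $ls$. Therefore,
for $l\geq1$, the spectral projection of $F_n$ corresponding to
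$\Sigma+ls$ is exactly $F_{n,l}\zeta^l$. This function is thus a limit
in $L^2$, and hence in $L^\alpha$, of linear combinations of translates
of $F_n$. Consequently, the process $X_n$ determines the variables
$$
S_l=\sum_p\varepsilon_pw_p\,\psi_{n,l}(x^p)\,\zeta_p^{\,l},\qquad l\geq1,
$$
where $w_p=(z_n^p)^{1/\alpha}$, $\zeta_p=\zeta_{n+1}(x^p)$, and the
points are numbered so that $w_1>w_2>\ldots$. Almost surely the
$\zeta_p$ are distinct and $\sum_pw_p^2|\psi_{n,l}(x^p)|^2<\infty$.

For an interval $I$ of integers let
$\kappa_I(\zeta)=|I|^{-1}\sum_{l\in I}\zeta^l$. Then $|\kappa_I|\leq1$,
and $\kappa_I(\zeta)\to0$ as $|I|\to\infty$ for $\zeta\neq1$. Fix
$k\geq0$, and take longer and longer intervals such that $\psi_{n,l}=1$
on $I\cup(I+k)$. Then
$$
\frac1{|I|}\sum_{l\in I}S_{l+k}\overline{S_l}
=\sum_pw_p^2\zeta_p^k
+\sum_{p\neq q}\varepsilon_p\varepsilon_qw_pw_q\,\zeta_p^k\,
\kappa_I(\zeta_p\overline{\zeta_q}).
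$$
Given the unsigned points, the second moment of the last sum is at most
$2\sum_{p\neq q}w_p^2w_q^2|\kappa_I(\zeta_p\overline{\zeta_q})|^2$,
which tends to $0$. So $X_n$ determines the Fourier coefficients of the
finite measure with masses $w_p^2$ at the points $\zeta_p$, and hence
all $w_p$ and $\zeta_p$. Now take longer and longer intervals on which
$\psi_{n,l}$ equals a given function $\psi$. In the same way,
$$
\frac1{|I|}\sum_{l\in I}S_l\,\zeta_p^{-l}
=\sum_q\varepsilon_qw_q\psi(x^q)\kappa_I(\zeta_q\overline{\zeta_p})
\longrightarrow\varepsilon_pw_p\psi(x^p)
$$
in probability. The choice $\psi=1$ gives $\varepsilon_p$, and the other
choices give $x_{\leq n}^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We begin by choosing the parameters. Let $\chi_1,\chi_2,\ldots$ be a
sequence that consists, for each $k$, of a dense subset of the mean zero
functions in $L^2(P_{\leq k})$. By weak mixing,
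$$
\vartheta_l(L)=\frac1{L^2}\sum_{t,t'=1}^L
\bigl|\langle\chi_l\circ R_t,\chi_l\circ R_{t'}\rangle\bigr|\to0
\quad\text{as } L\to\infty.
$$
Choose level $1$ in any way that satisfies (\ref{e:slow}). Whenever a
level $k$ has been chosen, fix dense sequences in $L^2(\cA_k)$ and in
$L^2(\cA_k^\pm)$. Their terms are functions of point processes whose
laws do not depend on the later levels. The {\it test variables of step}
$n$ are the first $n$ terms of each of these sequences for $k\leq n$. At
step $n$ we choose level $n+1$, in the following order.

(a) Take $s_{n+1}$ as in Lemma \ref{l:decode}. Approximate each test
variable in $L^2(\cA_n^\pm)$ within $1/n$ by a bounded Lipschitz
function of finitely many $X_n(t)$. The joint law of the variables
involved does not depend on the later choices.

(b) Take $\beta_{n+1}\geq2^{n+1}$ so large that Lemma \ref{l:forget}
approximates each test variable in $L^2(\cA_n)$ within $1/n$.

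(c) Take $L_{n+1}>L_n$ larger than all $|t|$ used in (a), and such that
\begin{equation} \label{e:L}
\|\Lambda_n\|_\infty\bigl(\vartheta_l(L_{n+1})+L_{n+1}^{-1}\bigr)
\leq1/n,\qquad l\leq n.
\end{equation}

(d) Take $\delta_{n+1}\leq\min(\delta_n/2,\,1/(4L_{n+1}))$ so small that
each of the following substitutions changes the approximations by at
most $1/n$ in $L^2$: $X(t)$ for $X_n(t)$ in (a); $W_i^r(h)$ for
$W_{i,n}^r(h)$ in (b); and, if $n>1$, $W_n^r(k_n)$ for $W_{n,n}^r(k_n)$
in part (b) of step $n-1$. This is possible by (\ref{e:X.close}) and
(\ref{e:W.close}), since $k_n$ is already known.

(e) Take $C_{n+1}$ as in Lemma \ref{l:slow}.

With these choices, each test variable of step $n$ in $L^2(\cA_n)$ is
within $3/n$ of a $\sigma(W)$-measurable variable, and each one in
$L^2(\cA_n^\pm)$ is within $2/n$ of a $\sigma(\BX)$-measurable variable.
A test variable of one step is a test variable of all later steps.
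Therefore
\begin{equation} \label{e:generate}
\sigma(W)=\sigma(N),\qquad\sigma(\BX)=\sigma(N^\pm).
\end{equation}
The Poisson suspension is thus isomorphic to $\cG_\infty$, and $\BX$ is
isomorphic to $\cG_\infty\times\cG_\infty$, which is again $\cG_\infty$.
By Theorem \ref{t:bands} with $O=\hat T$, the three systems are
isomorphic. They are weakly mixing and of zero entropy because $\sigma$
is atomless and singular.

It remains to check the properties of the flow. Let $a>0$,
$B\subset\{z_k>a\}$, $n>k\geq0$ and $L=L_{n+1}$. By (\ref{e:Z}) and
(\ref{e:Z.shift}),
$z_k\circ\tilde\phi_t\leq\|\Lambda_n\|_\infty z_nD_n(e_t)$. Hence, by
(\ref{e:Delta}), (\ref{e:D}) and (\ref{e:mu}),
\begin{equation} \label{e:wander}
\mu\Bigl(\bigcup_{t=1}^L\tilde\phi_{-t}B\Bigr)
\leq\frac{\|\Lambda_n\|_\infty}{a}\int\max_{t=1,\ldots,L}D_n(e_t)\,dm
\leq\frac{2\|\Lambda_n\|_\infty}{a},
\end{equation}
the integral being at most $1+4L\delta_{n+1}$. If $B_0\subset E$ is
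wandering for $\phi_1$, take $k=0$, $a=1$ and $B=B_0\times(1,\infty)$.
Then (\ref{e:wander}) and (\ref{e:L}) give $m(B_0)\leq2/n$ for all $n$.
So the flow is conservative.

Let $\Phi$ be a $(\tilde\phi_t)$-invariant function with $|\Phi|\leq1$.
In the coordinates $x_{\leq k}$ and $(z_k,x_{>k})$, both $\mu$ and
$\tilde\phi_t$ are products. Suppose that $B$ depends only on
$(z_k,x_{>k})$, and that $\chi_l$ is a function of $x_{\leq k}$ with
$l\leq n$. The function
$L^{-1}\sum_{t=1}^L(\chi_l\one_B)\circ\tilde\phi_t$ has squared
$L^2(\mu)$-norm at most $\mu(B)\vartheta_l(L)$, and it vanishes outside
the set in (\ref{e:wander}). By the invariance of $\Phi$, the
Cauchy--Schwarz inequality and (\ref{e:L}),
$$
\Bigl|\int\Phi\,\chi_l\one_B\,d\mu\Bigr|^2\leq\frac{2\mu(B)}{an}.
$$
Letting $n\to\infty$, we see that for every $k$ the function $\Phi$
depends only on $(z_k,x_{>k})$.

Consequently, integrating $\Phi$ over $x_{>k}$ with respect to $m$, with
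$z$ fixed, gives a function $h_k(\log z_k)$. By martingale convergence
$h_k(\log z_k)\to\Phi$ a.e. For $n>k$ and a.e.\ $w$,
$$
h_k(w)=\int h_n\Bigl(w-\sum_{k<j\leq n}\log G_j(1)\Bigr)\,dm.
$$
Under $m$ the terms of the sum are independent, and the $j$th term takes
each value in $\log\beta_j+K$ with the same probability, at least $1/6$.
Fix $w'\in K\setminus\{0\}$. Condition on which terms lie in
$\log\beta_j+\{0,w'\}$ and on the values of the others. The sum is then
a constant plus $w'$ times a symmetric binomial variable whose number of
trials tends to infinity. So the total variation distance between the
law of the sum and its translate by $w'$ tends to $0$. It follows that
$h_k$ is a.e.\ invariant under translations by $K$, and hence by $\LL$.

Since $\sum_j1/\beta_j<\infty$, almost everywhere
$\log G_j(1)\in\log\beta_j+K$ for all large $j$. Thus the sequence
$$
\log z_k+\sum_{j\leq k}\log\beta_j\pmod{\LL}
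$$
is eventually constant. Call its limit $\Theta\in\R/\LL$. It is
invariant, since a.e.\ $z_k\circ\tilde\phi_t=z_k$ for large $k$, and we
have just shown that every bounded invariant function is a function of
$\Theta$. Dilating $z$ by $e^w$ adds $w$ to $\Theta$. Hence the dilations
act on the ergodic components as the translation on $\R/\LL$, and the
flow $(\phi_t)$ is ergodic. As $f\neq0$, the supports of the $f_t$ cover
$E$. The process $\BX$ is ergodic, so the flow is null by Theorem 3.1 of
\cite{samorodnitsky:2005}, and it has the prescribed type.
\end{proof}

The Maharam extension is ergodic in type ${\rm III}_1$ and is not ergodic
in the other types. It is always conservative, by (\ref{e:wander}) and
(\ref{e:L}). Since cascades exist (Example \ref{ex:cascade}), we obtain
the following answer to the question quoted in the introduction.

\begin{corollary} \label{c:poisson}
There is a conservative ergodic transformation preserving an infinite
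measure whose Poisson suspension has zero entropy and is isomorphic to a
stationary Gaussian sequence. This suspension is also isomorphic to
suspensions of transformations that are not isomorphic to the given one.
The same holds in continuous time.
\end{corollary}

\begin{remark} \label{rk:levy}
{\rm
The type in Theorem \ref{t:main} can be read from the law of $\BX$, so it
does not come from a redundant representation. The process is a function
of the paths $(\varepsilon z^{1/\alpha}f_t(x),\,t\in T)$ contributed by
the points of $N^\pm$. By (\ref{e:generate}) these paths determine
$N^\pm$, so almost every point is determined by its path. Hence the
Maharam extension, together with its dilations, is the shift on the
L\'evy measure of $\BX$, taken modulo the sign.
}
\end{remark}

\section{Examples} \label{s:examples}

The first example shows that cascades exist in both discrete and
continuous time. The second shows that some assumption on the spectral
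measure is needed.

\begin{example} \label{ex:cascade}
{\rm
Let $\ell_{i,k}=2^kk^{-2i}$. Let $\pi_i$ be the law of a sequence of
independent integers $(n_k,\,k\geq1)$ in which $n_k=n$ with probability
proportional to $e^{-|n|/\ell_{i,k}}$. The mean of $|n_k|$ is
$1/\sinh(1/\ell_{i,k})\leq\ell_{i,k}$. Let $\sigma_i$ be $2^{-i}$ times
the law under $\pi_i$ of
$$
2\pi\sum_{k=1}^\infty n_k2^{-k^2}\in\hat T.
$$
These measures are symmetric. We show that $\sigma=\sum_i\sigma_i$ is a
cascade.

Let $(n_k')$ be integers with $c=\sum_k|n_k'|/\ell_{i,k}<\infty$.
Translation by $(n_k')$ changes the $\pi_i$-probability of every cylinder
by a factor between $e^{-c}$ and $e^c$, so
$2\pi\sum_kn_k'2^{-k^2}\in Q(\sigma_i)$. If $(n_k')$ has the law
$\pi_{i+1}$, the mean of $c$ is at most $\sum_kk^{-2}$. This proves
(\ref{e:cascade}).

Let $\varrho_k(v)$ be the distance from $2^{(k-1)^2}v/2\pi$ to the
nearest integer. Under $\pi_i$, the number $2^{(k-1)^2}v/2\pi$ equals,
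modulo $1$, $n_k2^{1-2k}$ plus a term whose absolute value has mean
$O(2^{-3k})$. Hence $2^{k-1}k^{2i}\varrho_k-|n_k|/\ell_{i,k}\to0$ in
probability, and $2^{k-1}k^{2i}\varrho_k$ converges in law to a standard
exponential variable. The limit has no atoms, so $\sigma_i$ has none.
Moreover,
$$
\frac{\log(2^k\varrho_k)}{\log k}\longrightarrow-2i
\quad\text{in $\sigma_i$-measure,}
$$
while the same ratio tends to $+\infty$ locally in Lebesgue measure.
Along a subsequence all these limits hold almost everywhere. So the
$\sigma_i$ and the Lebesgue measure are mutually singular.

Computing the characteristic functions, we conclude that the stationary
Gaussian process with covariance function
$$
\sum_{i=1}^\infty2^{-i}\prod_{k=1}^\infty
\left(1+\frac{\sin^2\bigl(\pi t\,2^{-k^2}\bigr)}
{\sinh^2\bigl(2^{-k-1}k^{2i}\bigr)}\right)^{-1},\qquad t\in T,
$$
is ergodic, has zero entropy, and is isomorphic to a Poisson suspension
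and to a \SaS\ process for every $0<\alpha<2$.
}
\end{example}

\begin{example} \label{ex:simple}
{\rm
Consider an ergodic stationary Gaussian sequence with simple spectrum.
Its spectral measure is atomless and singular. By Proposition 5.13 of
\cite{janvresse:roy:delarue:2017}, it has no Poisson suspension as a
factor. So the conclusion of Theorem \ref{t:main} does not hold for all
atomless singular measures. We have shown that being a cascade is
sufficient, and we do not claim that it is necessary.
}
\end{example}

\end{document}
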